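\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,times}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bdry}{\partial}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\s}{\vskip.1in}
\newcommand{\n}{\noindent}
\newcommand{\be}{\begin{enumerate}}
\newcommand{\ee}{\end{enumerate}}

\begin{document}

\title{Weak fillings and holomorphic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{contact structure, weak filling, Giroux torsion, twisted
coefficients, Floer homology, Gromov--Taubes invariant}

\subjclass[2020]{Primary 57K33; Secondary 57K43, 57R58.}

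\begin{abstract}
We prove that every weak symplectic filling of a contact $3$-manifold
with vanishing untwisted contact invariant contains a symplectic torus
with trivial normal bundle. The pairings of the twisted invariant with
a weak filling are computed by a product of factors
$(e^{[T]}-1)^{\pm1}$, indexed by holomorphic tori $T$ in the filling.
\end{abstract}

\maketitle

\s
A compact symplectic $4$-manifold $(W,\omega)$ is a {\em weak filling}
of a contact $3$-manifold $(M,\xi)$ if $M$ is its oriented boundary
and $\omega|_\xi>0$. It is a {\em strong filling} if, in addition,
$\omega|_M=d\alpha$ for a contact form $\alpha$ defining $\xi$. The
two notions were first separated on the $3$-torus. Giroux~\cite{Gi}
observed that $T^2\times D^2$, with a product symplectic form, weakly
fills each of the contact structures
$$\xi_n=\ker\big(dz+\cos(2\pi nz)\,dx-\sin(2\pi nz)\,dy\big),\qquad n\geq1,$$
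and Eliashberg~\cite{El1} showed that $\xi_n$ has no strong filling
when $n\geq 2$.

Throughout, contact structures are positive and cooriented. Contact
manifolds are closed, and both they and their fillings are connected
unless we say otherwise. We write $\F=\Z/2$.

Floer homology sees the difference between the two kinds of filling
through its coefficients. A strong filling forces the untwisted
Ozsv\'ath--Szab\'o contact invariant to be nonzero, whereas a weak
filling only forces the twisted one to be nonzero~\cite{OSz2,Gh}.
Ghiggini and Honda~\cite{GH} showed how a torus produces this
discrepancy:

\begin{thm}[Ghiggini--Honda]\label{thm: GH}
Let $\xi'$ be the result of a full Lutz twist on $(M,\xi)$ along a
pre-Lagrangian torus $T$. With coefficients in $\Z[H_2(M;\Z)]$, and up
to units,
$$\underline{c}(M,\xi')=(e^{[T]}-1)\cdot\underline{c}(M,\xi).$$
\end{thm}

Setting $e^{[T]}=1$ recovers the vanishing theorem of \cite{GHV}.
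Further vanishing results, and further weakly but not strongly
fillable examples, are found in \cite{Gh,Ma,We,NW}. These all start
from tori in $M$. It is natural to ask whether a torus is always
responsible, or whether some unrelated mechanism can kill the
untwisted invariant of a weakly fillable contact structure.

Our main theorem says that there is always a torus, provided one looks
for it in the filling. Let $A\subset H_2(W;\Z)$ be the image of
$H_2(M;\Z)$.

\begin{thm}\label{thm: main}
Let $(W,\omega)$ be any weak filling of $(M,\xi)$, and suppose that
the untwisted contact invariant $c^+(M,\xi;\F)\in HF^+(-M;\F)$ is
zero. Then the interior of $W$ contains pairwise disjoint, embedded
symplectic tori $T_1,\dots,T_k$, $k\geq1$, with trivial normal
bundles, such that
$$m_1[T_1]+\dots+m_k[T_k]\in A$$
for some positive integers $m_i$.
\end{thm}

Nothing is assumed about tori in $M$, and $\omega$ is not deformed.
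The hypothesis holds whenever the invariant in $\widehat{HF}(-M)$
vanishes, over $\Z$ or over $\F$. A strong filling contains no such
collection of tori, because $\omega$ vanishes on $A$.

The factor in Theorem~\ref{thm: GH} also reappears in the filling. To
explain this we pass to monopole Floer homology. Let $\Bbbk$ be an
algebraically closed field of characteristic $2$. A character
$\chi\colon H_2(M;\Z)\to\Bbbk^\times$ determines a twisted contact
invariant $\psi(\xi;\chi)$. We say that $\chi$ {\em extends over $W$}
if it is pulled back from a character of $H_2(W;\Z)/\mathrm{torsion}$.
In that case the pairings of $\psi(\xi;\chi)$ with the relative
invariants of $W$ are, up to nonzero scalars, the sums
\begin{equation}\label{eqn: pairing}
\sum_{a\in A}\chi(a)\,\sw(b+a),\qquad b\in H_2(W;\Z),
\end{equation}
where $\sw\colon H_2(W;\Z)\to\F$ is the Kronheimer--Mrowka invariant
of $(W,\xi)$; see Section~\ref{section: preliminaries}.

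Given an $\omega$-compatible almost complex structure $J$, a {\em
$J$-torus} will mean an embedded $J$-holomorphic torus in $W$ of
self-intersection zero. A $J$-torus is {\em peripheral} if it belongs
to a finite collection of $J$-tori $T_i$ with $\sum m_i[T_i]\in A$ for
some positive integers $m_i$. Let $\Lambda\subset H_2(W;\Z)$ be the
subgroup generated by $A$ and the classes of the peripheral $J$-tori.

\begin{thm}\label{thm: product}
Let $(W,\omega)$ be a weak filling of $(M,\xi)$, and let $J_0$ be an
$\omega$-compatible almost complex structure with $J_0\xi=\xi$. For a
generic compatible $J$ near $J_0$, the peripheral $J$-tori are
pairwise disjoint, and there are signs $\epsilon(T)=\pm1$ such that
\begin{equation}\label{eqn: product}
\sum_{b\in\Lambda}\sw(b)\,e^b=
\prod_{T\ \mathrm{peripheral}}\big(e^{[T]}-1\big)^{\epsilon(T)}.
\end{equation}
\end{thm}

The left-hand side lies in $\F[\Lambda]$. The product may be infinite,
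and is taken in the Novikov ring of series over $\F$ having finitely
many terms $e^b$ below any given value of $\omega(b)$.

The first consequence is that Giroux's filling is present in every
example.

\begin{cor}
For a symplectic $4$-manifold without boundary, not necessarily
compact, the following are equivalent:
\be
\item It contains a domain which weakly fills a contact manifold with
$c^+(M,\xi;\F)=0$.
\item It contains a symplectic torus with trivial normal bundle.
\ee
\end{cor}

\begin{proof}
Theorem~\ref{thm: main} shows that (1) implies (2). A torus as in (2)
has a product neighborhood $T^2\times D^2$. This weakly fills
$(T^3,\xi_2)$, whose untwisted invariant is zero by
Theorem~\ref{thm: GH}.
\end{proof}

Niederkr\"uger and Wendl~\cite{NW} used pre-Lagrangian tori in the
boundary to build many different weak fillings. The vanishing of the
contact invariant is already enough for this.

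\begin{cor}
Suppose $(M,\xi)$ is weakly fillable and $c^+(M,\xi;\F)=0$.
\be
\item Every finitely generated group is a quotient of the fundamental
group of a minimal weak filling of $(M,\xi)$. In particular, these
fillings have infinitely many homotopy types.
\item If $(M',\xi')$ satisfies the same hypotheses, then
$(M,\xi)\sqcup(M',\xi')$ has a connected weak filling.
\ee
\end{cor}

\begin{proof}
(1) Take a torus $T\subset W$ from Theorem~\ref{thm: main}, and form
the symplectic sum~\cite{Go} of $W$ and $T^2\times\Sigma_g$ along $T$
and $T^2\times\{pt\}$. The result is a weak filling of $(M,\xi)$
containing $T^2\times(\Sigma_g-D^2)$. Projecting this piece and
collapsing its complement gives a $\pi_1$-surjective map to
$\Sigma_g$. Hence the fundamental group surjects onto a free group of
rank $g$, and blowing down does not affect this.

(2) Rescale the two fillings so that the chosen tori have equal area,
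and take their symplectic sum.
\end{proof}

Read in the other direction, Theorem~\ref{thm: main} extends the
untwisted nonvanishing theorem from strong fillings to all weak
fillings without such tori. For example:

\begin{cor}
$\mbox{}$
\be
\item Suppose that $\omega$ vanishes on $\pi_2(W)$ and that $\pi_1(W)$
contains no copy of $\Z^2$. Then every contact structure weakly filled
by $(W,\omega)$ has $c^+(M,\xi;\F)\neq0$, and there are only finitely
many such contact structures up to diffeomorphism.
\item A positive contact structure sufficiently close to a cooriented
taut $C^2$ foliation of a closed hyperbolic $3$-manifold $M$ has
nonzero invariant in $\widehat{HF}(-M;\F)$.
\ee
\end{cor}

\begin{proof}
(1) A map $T^2\to W$ is not injective on $\pi_1$. Some finite cover of
it therefore kills an essential simple closed curve and is homologous
to a sphere. Thus every torus has zero area, and
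Theorem~\ref{thm: main} applies. The contact structures in question
are tight and, by \cite{GHV}, have no Giroux torsion. Finiteness now
follows from \cite[Th\'eor\`eme~6]{CGiH}.

(2) By \cite{ET}, $M\times[-1,1]$ weakly fills the disjoint union of
the given contact manifold and a second one. Join the two by a
Weinstein $1$-handle. The resulting filling is homotopy equivalent to
$M\vee S^1$, so (1) applies. Finally, the invariant in $\widehat{HF}$
of a connected sum is the tensor product of the invariants of the
summands~\cite{OSz1}.
\end{proof}

After a Lutz twist along $T$, the twisted invariant vanishes at every
character which is trivial on $[T]$. Theorem~\ref{thm: product} gives
a statement in the opposite direction.

\begin{cor}
Suppose that $\chi$ extends over $W$ and that $\psi(\xi;\chi)=0$. For
$J$ as in Theorem~\ref{thm: product}, at least one of the following
holds:
\be
\item $W$ contains infinitely many pairwise disjoint $J$-tori.
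\item There is a $J$-torus $T$ whose class has finite order $m$ in
$H_2(W;\Z)/A$, and $\chi(m[T])=1$.
\ee
\end{cor}

\begin{proof}
Write $\Lambda=\Lambda_0\oplus\Z^r$, where $\Lambda_0$ consists of the
elements of finite order modulo $A$. Since $\Bbbk^\times$ is
divisible, $\chi$ extends from $A$ to $\Lambda_0$. Define a ring
homomorphism $\rho\colon\F[\Lambda]\to\Bbbk[\Z^r]$ by
$\rho(e^{(b,v)})=\chi(b)x^v$. Let $P$ be the left-hand side of
Equation~\ref{eqn: product}. All the sums (\ref{eqn: pairing}) vanish,
so grouping the terms of $P$ by cosets of $A$ gives $\rho(P)=0$.

If (1) fails, then the product is finite, and in $\F[\Lambda]$ we have
$$P\cdot\prod_{\epsilon(T)=-1}(e^{[T]}-1)=\prod_{\epsilon(T)=1}(e^{[T]}-1).$$
As $\Bbbk[\Z^r]$ is a domain, $\rho(e^{[T]})=1$ for some $T$. This
torus satisfies (2).
\end{proof}

We do not prove the stronger geometric statement that a weak filling
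without the tori of Theorem~\ref{thm: main} can be deformed into a
strong filling, and we leave it as a question. Note also that tori in
the filling do not force the invariant to vanish, since
$T^2\times D^2$ weakly fills the Stein fillable structure $\xi_1$.

\s
The tori are supplied by Taubes' theorem~\cite{T2}, applied to a
closed symplectic manifold containing $W$. The point of the proof is
that, for a suitable cap, they cannot leave $W$. Once they are inside
$W$, they have zero intersection with every class from the boundary,
and this determines their topology. Capping a filling through a
surface bundle follows Eliashberg~\cite{El2} and
Ozsv\'ath--Szab\'o~\cite{OSz2}, and the preliminary surgery to a
homology sphere is as in Etnyre~\cite{Et}. The confinement argument is
in the spirit of the integrated maximum principle of
Abouzaid--Seidel~\cite{AS}. The general expectation that Floer
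invariants of symplectic cobordisms count holomorphic curves is
familiar from embedded contact homology~\cite{Hu}.

Section~\ref{section: preliminaries} states the results we use from
gauge theory. In Section~\ref{section: caps} we build the closed
manifold and compare its invariants with those of $W$.
Theorem~\ref{thm: main} is proved in Section~\ref{section: proof}, and
the contribution of each torus is determined in
Section~\ref{section: determination}.

\section{Preliminaries}\label{section: preliminaries}

On a symplectic $4$-manifold with canonical class $K$ we put
$$d(a)=a\cdot a-K\cdot a.$$
Homology classes act on Spin$^c$ structures through Poincar\'e
duality. All Seiberg--Witten invariants below are reduced modulo $2$,
and are defined to be zero unless the moduli space has expected
dimension zero.

\subsection{Monopoles and contact boundaries}

Let $W$ be a compact oriented $4$-manifold with contact boundary
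$(M,\xi)$. The set $\mathrm{Spin}^c(W,\xi)$ consists of Spin$^c$
structures on $W$ together with an identification along $M$ with the
one induced by $\xi$. It is an affine space over
$H^2(W,M;\Z)=H_2(W;\Z)$, and the fibers of the forgetful map to
$\mathrm{Spin}^c(W)$ are the orbits of $A$. Kronheimer and
Mrowka~\cite{KM1} define a finitely supported function
$$\sw_{W,\xi}\colon\mathrm{Spin}^c(W,\xi)\to\F.$$
A weak filling has a canonical element $\fs_\omega$, and we abbreviate
$\sw(a)=\sw_{W,\xi}(\fs_\omega+a)$. The corresponding moduli space has
expected dimension $d(a)$, and $\sw(0)=1$ by \cite[Theorem~1.1]{KM1}.

The contact invariant $\psi(\xi;\chi)$ lies in the monopole Floer
group of $-M$ which pairs with $\widehat{HM}(M;\chi)$. If $\chi$
extends over $W$, then each $\mathfrak{u}\in\mathrm{Spin}^c(W)$ has a
relative invariant
$\varphi(W,\mathfrak{u};\chi)\in\widehat{HM}(M;\chi)$. We omit $\chi$
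when working with untwisted coefficients in $\F$.

\begin{thm}[{\cite[Proposition~6.8]{KMOS}}]\label{thm: pairing}
If $\fs\in\mathrm{Spin}^c(W,\xi)$ has underlying Spin$^c$ structure
$\mathfrak{u}$, then, up to a nonzero scalar,
$$\langle\psi(\xi;\chi),\varphi(W,\mathfrak{u};\chi)\rangle
=\sum_{a\in A}\chi(a)\,\sw_{W,\xi}(\fs+a).$$
\end{thm}

\n{\em Remark.} In \cite{KMOS} the twisting is specified by a relative
real $2$-cycle and a homomorphism $\R\to\Bbbk^\times$. Every character
of $H_2(W;\Z)/\mathrm{torsion}$ arises in this way, because
$\Bbbk^\times$ is divisible. The formula is written there as a sum
over $\mathfrak{u}$. It is proved by stretching the neck along $M$,
which treats each $\mathfrak{u}$ separately.

\s
The isomorphisms of Colin--Ghiggini--Honda~\cite{CGH} and
Taubes~\cite{T4}, from Heegaard Floer homology through embedded
contact homology to monopole Floer homology, respect the contact
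classes. Thus
\begin{equation}\label{eqn: equivalence}
c^+(M,\xi;\F)=0\quad\Longleftrightarrow\quad\psi(\xi)=0.
\end{equation}

Following Mrowka and Rollin, a symplectic cobordism $(Z',\sigma)$ from
$(M,\xi)$ to $(Y,\xi')$ is {\em special} if $\sigma$ is a
symplectization near the concave end $M$, is positive on $\xi'$ at the
convex end $Y$, and the map $H^1(Z',Y)\to H^1(M)$ is zero. Extending
by the canonical Spin$^c$ structure of $\sigma$ defines a map
$$j\colon\mathrm{Spin}^c(W,\xi)\to\mathrm{Spin}^c(W\cup Z',\xi'),$$
which commutes with the action of $H_2(W;\Z)$.

\begin{thm}[{\cite[Theorem~D]{MR}}]\label{thm: excision}
If $Z'$ is special, then $\sw_{W\cup Z',\xi'}\circ j=\sw_{W,\xi}$.
\end{thm}

We need two more facts about monopole Floer homology. The first is the
composition law for the invariants of closed manifolds
\cite[Sections~3.5, 3.6 and 27.4]{KM2}, and the second is
\cite[Lemma~2.2]{KM3}.

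\begin{thm}[Kronheimer--Mrowka]\label{thm: gluing}
$\mbox{}$
\be
\item Let $X=W'\cup_YV$ be closed, with $Y$ connected and
$b^+(V)\geq2$, and fix $\mathfrak{v}\in\mathrm{Spin}^c(V)$. There is a
linear map $\ell\colon\widehat{HM}(Y,\mathfrak{v}|_Y)\to\F$ such that
$$\ell(\varphi(W',\mathfrak{u}))=
\sum_{\fs|_{W'}=\mathfrak{u},\ \fs|_V=\mathfrak{v}}\SW_X(\fs)$$
whenever $\mathfrak{u}|_Y=\mathfrak{v}|_Y$.
\item If $Y$ fibers over the circle with connected fiber $F$ of genus
$g\geq2$, and $|\langle c_1(\mathfrak{t}),[F]\rangle|=2g-2$, then
$\widehat{HM}(Y,\mathfrak{t})$ has dimension at most one over $\F$.
\ee
\end{thm}

\subsection{Counting holomorphic curves}

Let $(X,\Omega)$ be a closed symplectic $4$-manifold, and let $\J(X)$
be the space of compatible almost complex structures with the
$C^\infty$ topology. By a {\em $J$-curve} we mean a finite union of
closed irreducible $J$-holomorphic curves with positive integer
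multiplicities.

For $a\in H_2(X;\Z)$ with $d(a)=0$, let $\mathcal{H}(a,J)$ be the set
of $J$-curves $\{(C_i,m_i)\}$ in the class $a$ with the following
properties: the $C_i$ are connected, embedded and pairwise disjoint;
$d([C_i])=0$; and $m_i=1$ unless $C_i$ is a torus of self-intersection
zero.

\begin{thm}[Taubes \cite{T1,T2}]\label{thm: Taubes}
Suppose $b^+(X)\geq2$. There is a residual set
$\mathcal{G}\subset\J(X)$ such that, for $J\in\mathcal{G}$ and
$d(a)=0$, the set $\mathcal{H}(a,J)$ is finite and
$$\SW_X(\fs_\Omega+a)\equiv
\sum_{\{(C_i,m_i)\}\in\mathcal{H}(a,J)}\ \prod_i r(C_i,m_i)\pmod 2.$$
In particular $\SW_X(\fs_\Omega)=1$. The integers $r(C,m)$ depend only
on $J$ near $C$. For a torus $T$ of self-intersection zero, the series
$f_T(x)=1+\sum_{m\geq1}r(T,m)x^m$ is one of
\begin{equation}\label{eqn: weights}
\frac1{1-x},\qquad 1+x,\qquad\frac{1+x}{1+x^2},\qquad
\frac{(1+x)(1-x^2)}{1+x^2},
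\end{equation}
or the reciprocal of one of these.
\end{thm}

See also \cite{IP} for these generating functions and their products.

\section{Caps and relative invariants}\label{section: caps}

From now on we fix a weak filling $(W,\omega)$ of $(M,\xi)$, a contact
form $\alpha$, and an $\omega$-compatible $J_0$ with $J_0\xi=\xi$. We
write $\omega_0=\omega|_M$.

\begin{lemma}\label{lemma: cap}
There is a compact symplectic manifold $(Z,\sigma)$ with
$\bdry Z=-M$, with $\sigma=d(r\alpha)$ on a collar
$[1,1+\varepsilon)\times M$, and with a decomposition $Z=Z'\cup_YV$
such that:
\be
\item[(i)] $Y$ fibers over the circle with symplectic fiber $F$ of
genus $g\geq2$, and $H_2(Y;\Z)=\Z[F]$;
\item[(ii)] $Z'$ is a special cobordism from $(M,\xi)$ to $(Y,\xi')$
for some $\xi'$, and $b^+(V)\geq2$;
\item[(iii)] the map $H^1(Z;\Z)\to H^1(M;\Z)$ is zero;
\item[(iv)] the pullback of $\omega_0$ to the collar extends to a
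closed $2$-form on $Z$ which vanishes near $V$.
\ee
\end{lemma}

\begin{proof}
Attach Weinstein $2$-handles along a Legendrian link whose components
form a basis of $H_1(M;\Q)$. This gives a cobordism $Z_1$ with
$b_1(Z_1)=0$. Surgery on a knot of infinite order in homology lowers
$b_1$ by one, so the convex end $M_1$ is a rational homology sphere.

Choose a supporting open book for $M_1$ with connected binding and
page of genus $g\geq2$. By \cite[Theorem~1.1]{El2}, the symplectic
form extends over a $2$-handle attached along the binding with the
page framing, so that it is positive on the fibers of the new boundary
$Y$. Let $Z'$ be the union of $Z_1$ and this handle. Since $Y$ is the
$0$-surgery on a null-homologous knot in $M_1$, we have $b_1(Y)=1$,
which gives (i).

By \cite{ET}, the fibration is approximated by a positive contact
structure $\xi'$, on which the symplectic form is still positive. The
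cobordism $Z'$ is built from $Y$ with $2$-handles only, so
$H^1(Z',Y)=0$ and $Z'$ is special. Now cap off $Y$ symplectically,
using \cite[Theorem~1.3]{El2}. Push $F$ into the interior of the cap
and take the symplectic sum with $F\times T^2$ along it. The resulting
cap $V$ contains $F\times(T^2-D^2)$, so $b^+(V)\geq2g$. This proves
(ii).

The map in (iii) factors through $H^1(Z_1;\Z)=0$. Finally,
$H^3(Z_1,M;\R)=0$, so $\omega_0$ extends to a closed form on $Z_1$.
The extension is exact near $M_1$, and we cut off a primitive there to
obtain (iv).
\end{proof}

We continue to write $\omega_0$ for the extension in (iv). Since
$\alpha\wedge\omega_0>0$, the neighborhood theorem for hypersurfaces
gives a collar $(-\varepsilon,0]\times M\subset W$ on which
$\omega=\omega_0+d(t\alpha)$. This expression is symplectic for all
$t\geq0$, because its square is
$2\,dt\wedge\alpha\wedge(\omega_0+t\,d\alpha)$. For $\tau>0$ we set
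$t=\tau r$ and define
$$X=W\cup([0,\tau]\times M)\cup Z,\qquad
\Omega=\begin{cases}
\omega&\text{on }W,\\
\omega_0+d(t\alpha)&\text{on }[0,\tau]\times M,\\
\omega_0+\tau\sigma&\text{on }Z.
\end{cases}$$
Let $Z^+=\{\frac12\leq r\leq1\}\cup Z$, and extend $\sigma$ to $Z^+$
by $d(r\alpha)$. On this fixed compact manifold
$\Omega/\tau=\sigma+\omega_0/\tau$ tends to $\sigma$ as
$\tau\to\infty$. In particular, $\Omega$ is symplectic for large
$\tau$.

\begin{lemma}\label{lemma: kappa}
For large $\tau$ there are an $\Omega$-compatible almost complex
structure $J_1$ on $X-\Int W$ and a closed $2$-form $\kappa$ on $X$
such that:
\be
\item[(i)] $J_1$ preserves $\xi$ on each level $M_t=\{t\}\times M$,
$0\leq t\leq\tau$, and agrees with $J_0$ along $M_0$;
\item[(ii)] $\kappa$ vanishes outside $\Int Z^+$, tames $J_1$ on
$\Int Z^+$, and equals $\sigma$ on $Z$.
\ee
\end{lemma}

\begin{proof}
Choose a $\sigma$-compatible $J_Z$ on $Z^+$ which, for
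$\frac12\leq r\leq1$, is independent of $r$, preserves $\xi$, and
sends $\bdry_r$ to the Reeb vector field. On this collar put
$$|v|_\perp^2=dr(v)^2+\alpha(v)^2,\qquad|v|_\xi^2=d\alpha(v,J_Zv).$$
The sum of these two quadratic forms is a Riemannian metric.

As $\tau\to\infty$, the $\Omega$-orthogonal complement of $\xi$
converges to its $\sigma$-orthogonal complement. We can therefore
choose metrics on $Z^+$, converging to $\sigma(\cdot,J_Z\cdot)$, for
which $\xi$ is perpendicular to its $\Omega$-orthogonal complement on
the collar. Polar decomposition gives $\Omega$-compatible structures
$J_1$ which preserve $\xi$ on the collar and converge uniformly to
$J_Z$. The compatible structures preserving a given symplectic plane
form a contractible space, so $J_1$ extends over $0\leq t\leq\tau/2$
as required in (i).

Choose a smooth function $h(r)$ which vanishes for $r\leq\frac12$,
equals $r$ near $r=1$, and satisfies $h'\geq ch>0$ on $(\frac12,1]$
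for some constant $c>0$. Define $\kappa$ to be zero on $W$,
$d(h\alpha)$ for $0\leq r\leq1$, and $\sigma$ on $Z$. It tames $J_1$
on $Z$ when $\tau$ is large.

It remains to check positivity for $\frac12<r\leq1$. The kernel of
$dr\wedge\alpha$ is $\xi$, which is $J_1$-invariant, and the complex
structure induced by $J_1$ on $TX/\xi$ is close to the one induced by
$J_Z$. Fix $0<\delta<\min(1,c/2)$. For large $\tau$ we obtain
$$(dr\wedge\alpha)(v,J_1v)\geq\tfrac12|v|_\perp^2,\qquad
d\alpha(v,J_1v)\geq|v|_\xi^2-\delta\big(|v|_\perp^2+|v|_\xi^2\big).$$
Since $\kappa=h'\,dr\wedge\alpha+h\,d\alpha$, it follows that
$$\kappa(v,J_1v)\geq
h\Big(\big(\tfrac c2-\delta\big)|v|_\perp^2+(1-\delta)|v|_\xi^2\Big)>0$$
for $v\neq0$.
\end{proof}

Fix such a $\tau$. The map $H_2(W;\Z)\to H_2(X;\Z)$ is injective.
Indeed, its kernel is the image of the composition
$$H_3(X,W)\cong H^1(Z)\to H^1(M)\cong H_2(M)\to H_2(W),$$
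which is zero by Lemma~\ref{lemma: cap}(iii). We regard $H_2(W;\Z)$ as
a subgroup of $H_2(X;\Z)$.

The next proposition is a closed-manifold form of the Mrowka--Rollin
excision theorem. We deduce it from the statements of
Section~\ref{section: preliminaries}.

\begin{prop}\label{prop: compare}
If $a\in H_2(W;\Z)$ and $d(a)=0$, then $\sw(a)=\SW_X(\fs_\Omega+a)$.
\end{prop}

\begin{proof}
The manifold $W'=X-\Int V$ is a weak filling of $(Y,\xi')$. Both
$\Omega$ and $\sigma$ tame $J_1$ on $Z$, they are proportional near
$Y$, and $J_1$ preserves $\xi$ along the neck. Hence
$j(\fs_\omega)=\fs_\Omega$, and Theorem~\ref{thm: excision} gives
$$\sw(a)=\sw_{W',\xi'}(\fs_\Omega+a).$$

Let $\varphi_a$ be the relative invariant of $W'$ in the Spin$^c$
structure underlying $\fs_\Omega+a$. It lies in
$\widehat{HM}(Y,\mathfrak{t})$, where $\mathfrak{t}=\fs_\Omega|_Y$ is
independent of $a$. Apply Theorem~\ref{thm: pairing} to $W'$, and
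Theorem~\ref{thm: gluing}(1) with $\mathfrak{v}=\fs_\Omega|_V$. Since
$H_2(Y;\Z)=\Z[F]$, we get
\begin{align*}
\langle\psi(\xi'),\varphi_a\rangle&=\sum_{m\in\Z}\sw_{W',\xi'}(\fs_\Omega+a+m[F]),\\
\ell(\varphi_a)&=\sum_{m\in\Z}\SW_X(\fs_\Omega+a+m[F]).
\end{align*}
Now $a\cdot[F]=[F]\cdot[F]=0$ and $K\cdot[F]=2g-2$, so
$d(a+m[F])=-m(2g-2)$. Only $m=0$ contributes to either sum, and
therefore
$$\sw(a)=\langle\psi(\xi'),\varphi_a\rangle,\qquad
\SW_X(\fs_\Omega+a)=\ell(\varphi_a).$$
The linear maps $\langle\psi(\xi'),\cdot\rangle$ and $\ell$ both take
the value $1$ on $\varphi_0$. Their domain has dimension at most one
by Theorem~\ref{thm: gluing}(2), so they are equal.
\end{proof}

\section{Proof of Theorem~\ref{thm: main}}\label{section: proof}

We first show that the curves counted by Theorem~\ref{thm: Taubes}
stay in $W$. Let $\J(W)$ be the space of $\omega$-compatible almost
complex structures on $W$.

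\begin{lemma}\label{lemma: confine}
There is an open neighborhood $\mathcal{U}\subset\J(W)$ of $J_0$ with
the following property. Each $J\in\mathcal{U}$ has an extension
$\hat J\in\J(X)$ such that every $\hat J$-curve whose real homology
class comes from $W$ is contained in $\Int W$.
\end{lemma}

\begin{proof}
For an almost complex structure $J$ defined along $M_t$, put
$\beta_t=-(dt\circ J)|_{M_t}$. Recall that $M_t$ is {\em $J$-convex}
if $d\beta_t(v,Jv)>0$ for all nonzero $v\in\ker\beta_t$. This is a
$C^1$-open condition on the restriction of $J$ to $TX|_{M_t}$, and it
involves no derivative of $J$ in the $t$-direction. All the levels are
$J_1$-convex, since for $J_1$ the form $\beta_t$ is a positive
multiple of $\alpha$.

Let $J$ be close to $J_0$. Extend it smoothly and compatibly a little
beyond $M_0$. On a thin collar $0\leq t\leq\delta$, interpolate
between this extension and $J_1$ by averaging the associated metrics
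with a cutoff function of $t$ and applying polar decomposition. Call
the result $\hat J$. If $\mathcal{U}$ and then $\delta$ are small
enough, the restriction of $\hat J$ to each level of the thin collar
is $C^1$-close to $J_0|_{M_0}$. Thus every $M_t$, $0\leq t\leq\tau$,
is $\hat J$-convex, and $\hat J=J_1$ on $Z^+$.

Let $C$ be a $\hat J$-curve whose class comes from $W$. Since $\kappa$
is closed and vanishes on $W$, we have $\int_C\kappa=0$. The integrand
is nonnegative, and is positive at every immersed point of $C$ in
$\Int Z^+$. Immersed points are dense in $C$, so $C$ misses
$\Int Z^+$.

If a component of $C$ were not contained in $\Int W$, then $t$ would
attain a maximum $t_*\in[0,\tau/2]$ on its intersection with the
collar. Near the convex level $M_{t_*}$, the function $e^{Nt}$ is
strictly $\hat J$-plurisubharmonic for large $N$. This contradicts the
maximum principle.
\end{proof}

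The structure $\hat J$ need not belong to the set $\mathcal{G}$ of
Theorem~\ref{thm: Taubes}. The following lemma removes this
difficulty.

\begin{lemma}\label{lemma: generic}
There is a residual set $\mathcal{U}_0\subset\mathcal{U}$ such that,
for each $J\in\mathcal{U}_0$ and $a\in H_2(W;\Z)$, some extension
$J_a\in\mathcal{G}$ of $J$ has all its curves in the class $a$
contained in $\Int W$.
\end{lemma}

\begin{proof}
The restriction map $p\colon\J(X)\to\J(W)$ is continuous and open.
Choose dense open sets $G_n\subset\J(X)$ with
$\bigcap G_n\subset\mathcal{G}$, and a countable base $\{B_i\}$ of
$\J(X)$. The set $p(B_i\cap G_n)$ is open and dense in $p(B_i)$, so
$p(B_i)-p(B_i\cap G_n)$ is nowhere dense. Let $\mathcal{U}_0$ be the
complement in $\mathcal{U}$ of the union of these sets. For
$J\in\mathcal{U}_0$, each $G_n$ is dense in the fiber $p^{-1}(J)$. The
fiber is a Baire space, so $\mathcal{G}$ is dense in it.

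Take $J_i\in\mathcal{G}\cap p^{-1}(J)$ converging to $\hat J$. Suppose
that infinitely many $J_i$ admit a curve in the class $a$ which meets
$X-\Int W$. These curves all have the same area. By Gromov
compactness, in the form \cite[Proposition~3.3]{T3}, a subsequence
converges to a $\hat J$-curve, both as currents and in the Hausdorff
distance. The limit has real class $a$ and meets $X-\Int W$, contrary
to Lemma~\ref{lemma: confine}. We may therefore take $J_a=J_i$ for
large $i$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm: main}]
By (\ref{eqn: equivalence}) we have $\psi(\xi)=0$, so
Theorem~\ref{thm: pairing} gives
$$\sum_{a\in A}\sw(a)=0.$$
Since $\sw(0)=1$, there is a nonzero $a\in A$ with $\sw(a)=1$. Then
$d(a)=0$, and $\SW_X(\fs_\Omega+a)=1$ by
Proposition~\ref{prop: compare}.

Choose $J\in\mathcal{U}_0$. By Theorem~\ref{thm: Taubes} there is an
element $\{(T_i,m_i)\}$ of $\mathcal{H}(a,J_a)$. It has at least one
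component because $a\neq0$. By Lemma~\ref{lemma: generic}, the $T_i$
are disjoint embedded $J$-holomorphic curves in $\Int W$, and hence
are symplectic for $\omega$. The equality $\sum m_i[T_i]=a$ holds in
$H_2(W;\Z)$, since this group injects into $H_2(X;\Z)$.

The class $a$ is represented by a cycle in $\bdry W$, which is
disjoint from $T_i$. Therefore
$$0=a\cdot[T_i]=m_i\,[T_i]\cdot[T_i],$$
and the normal bundle of $T_i$ is trivial. As $d([T_i])=0$, we also
have $K\cdot[T_i]=0$. The adjunction formula shows that $T_i$ is a
torus.
\end{proof}

\n{\em Remark.} The same proof gives the same conclusion if
$\psi(\xi;\chi)=0$ for just one character $\chi$ which extends over
$W$.

\section{Determination of the factors}\label{section: determination}

In this section we prove Theorem~\ref{thm: product} for every
$J\in\mathcal{U}_0$. We begin by identifying the curves which
represent classes in $\Lambda$.

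\begin{lemma}\label{lemma: orthogonal}
Every class in $\Lambda$ has zero intersection with every closed
irreducible $J$-curve in $W$. Consequently the intersection form
vanishes on $\Lambda$, and distinct peripheral $J$-tori are disjoint.
\end{lemma}

\begin{proof}
Let $C$ be such a curve. Classes in $A$ are orthogonal to all of
$H_2(W;\Z)$. If $T_1,\dots,T_k$ are $J$-tori with $\sum m_i[T_i]\in A$
and $m_i>0$, it follows that
$$\sum_im_i\,[T_i]\cdot[C]=0.$$
Each term is nonnegative, by positivity of intersections when
$T_i\neq C$, and because $[T_i]\cdot[T_i]=0$ when $T_i=C$. So every
term vanishes, which proves the first assertion. The other two follow
on taking $C$ to be a peripheral torus and using positivity of
intersections again.
\end{proof}

\begin{lemma}\label{lemma: configurations}
Let $b\in\Lambda$ satisfy $K\cdot b=0$. Then $d(b)=0$, and
$\mathcal{H}(b,J_b)$ consists precisely of the finite collections
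$\{(T_i,m_i)\}$ of distinct peripheral $J$-tori with $m_i>0$ and
$\sum m_i[T_i]=b$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma: orthogonal}, $b\cdot b=0$ and any such collection
is disjoint. Hence $d(b)=0$ and the collection belongs to
$\mathcal{H}(b,J_b)$.

Conversely, let $\{(C_i,m_i)\}\in\mathcal{H}(b,J_b)$. The $C_i$ lie in
$W$ by Lemma~\ref{lemma: generic}, so Lemma~\ref{lemma: orthogonal}
gives
$$m_i\,[C_i]\cdot[C_i]=b\cdot[C_i]=0.$$
Together with $d([C_i])=0$ and adjunction, this shows that each $C_i$
is a $J$-torus.

It remains to see that $C_i$ is peripheral. If $T$ is peripheral, then
by definition $-[T]$ is congruent modulo $A$ to a nonnegative integer
combination of classes of $J$-tori. The same is trivially true of
$[T]$, and hence of every element of $\Lambda$. Applying this to $-b$,
we find a nonnegative combination $b'$ of classes of $J$-tori such
that $\sum m_i[C_i]+b'\in A$.
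\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: product}]
Disjointness was shown in Lemma~\ref{lemma: orthogonal}. Fix any
extension of $J$ in $\mathcal{G}$. By Gromov compactness, only
finitely many homology classes are represented by holomorphic tori
below a given area. Each of these classes contains finitely many
$J$-tori by Theorem~\ref{thm: Taubes}. Therefore
$$Q=\prod_{T\ \mathrm{peripheral}}f_T\big(e^{[T]}\big)$$
is a well-defined element of the Novikov ring over $\F$.

We compute the coefficient of $e^b$ in $Q$, for $b\in\Lambda$. If
$K\cdot b\neq0$, the coefficient is zero because $K$ vanishes on every
$J$-torus. In this case $d(b)=-K\cdot b\neq0$, so $\sw(b)=0$ as well.
If $K\cdot b=0$, then by Lemma~\ref{lemma: configurations} the
coefficient is
$$\sum_{\{(T_i,m_i)\}\in\mathcal{H}(b,J_b)}\ \prod_ir(T_i,m_i).$$
Here we use that the weights depend only on $J$, and not on its
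extension to $X$. This sum equals $\SW_X(\fs_\Omega+b)$ by
Theorem~\ref{thm: Taubes}, and hence $\sw(b)$ by
Proposition~\ref{prop: compare}. Thus
$$Q=\sum_{b\in\Lambda}\sw(b)\,e^b.$$

Finally, over $\F$ we have $1\pm x=x-1$ and $1\pm x^2=(x-1)^2$. The
four series in (\ref{eqn: weights}) reduce to
$$(x-1)^{-1},\qquad x-1,\qquad(x-1)^{-1},\qquad x-1.$$
So in all eight cases $f_T(x)=(x-1)^{\epsilon(T)}$ with
$\epsilon(T)=\pm1$, and Equation~\ref{eqn: product} follows.
\end{proof}

\begin{thebibliography}{KMOS}

\bibitem[AS]{AS} M.~Abouzaid and P.~Seidel, {\em An open string
analogue of Viterbo functoriality}, Geom. Topol. {\bf 14} (2010).

\bibitem[CGH]{CGH} V.~Colin, P.~Ghiggini and K.~Honda, {\em The
equivalence of Heegaard Floer homology and embedded contact homology},
Parts I--III, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 139} (2024).

\bibitem[CGiH]{CGiH} V.~Colin, E.~Giroux and K.~Honda, {\em Finitude
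homotopique et isotopique des structures de contact tendues}, Publ.
Math. Inst. Hautes \'Etudes Sci. {\bf 109} (2009).

\bibitem[El1]{El1} Y.~Eliashberg, {\em Unique holomorphically fillable
contact structure on the $3$-torus}, Internat. Math. Res. Notices
(1996).

\bibitem[El2]{El2} Y.~Eliashberg, {\em A few remarks about symplectic
filling}, Geom. Topol. {\bf 8} (2004).

\bibitem[ET]{ET} Y.~Eliashberg and W.~Thurston, {\em Confoliations},
University Lecture Series {\bf 13}, Amer. Math. Soc., 1998.

\bibitem[Et]{Et} J.~Etnyre, {\em On symplectic fillings}, Algebr.
Geom. Topol. {\bf 4} (2004).

\bibitem[Gh]{Gh} P.~Ghiggini, {\em Ozsv\'ath--Szab\'o invariants and
fillability of contact structures}, Math. Z. {\bf 253} (2006).

\bibitem[GH]{GH} P.~Ghiggini and K.~Honda, {\em Giroux torsion and
twisted coefficients}, arXiv preprint, April 2008.

\bibitem[GHV]{GHV} P.~Ghiggini, K.~Honda and J.~Van Horn-Morris, {\em
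The vanishing of the contact invariant in the presence of torsion},
arXiv:0706.1602.

\bibitem[Gi]{Gi} E.~Giroux, {\em Une structure de contact, m\^eme
tendue, est plus ou moins tordue}, Ann. Sci. \'Ecole Norm. Sup.
{\bf 27} (1994).

\bibitem[Go]{Go} R.~Gompf, {\em A new construction of symplectic
manifolds}, Ann. of Math. {\bf 142} (1995).

\bibitem[Hu]{Hu} M.~Hutchings, {\em Lecture notes on embedded contact
homology}, in Contact and Symplectic Topology, Bolyai Soc. Math. Stud.
{\bf 26}, 2014.

\bibitem[IP]{IP} E.~Ionel and T.~Parker, {\em The Gromov invariants of
Ruan--Tian and Taubes}, Math. Res. Lett. {\bf 4} (1997).

\bibitem[KM1]{KM1} P.~Kronheimer and T.~Mrowka, {\em Monopoles and
contact structures}, Invent. Math. {\bf 130} (1997).

\bibitem[KM2]{KM2} P.~Kronheimer and T.~Mrowka, {\em Monopoles and
Three-Manifolds}, Cambridge Univ. Press, 2007.

\bibitem[KM3]{KM3} P.~Kronheimer and T.~Mrowka, {\em Knots, sutures,
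and excision}, J. Differential Geom. {\bf 84} (2010).

\bibitem[KMOS]{KMOS} P.~Kronheimer, T.~Mrowka, P.~Ozsv\'ath and
Z.~Szab\'o, {\em Monopoles and lens space surgeries}, Ann. of Math.
{\bf 165} (2007).

\bibitem[Ma]{Ma} P.~Massot, {\em Infinitely many universally tight
torsion free contact structures with vanishing Ozsv\'ath--Szab\'o
contact invariants}, Math. Ann. {\bf 353} (2012).

\bibitem[MR]{MR} T.~Mrowka and Y.~Rollin, {\em Legendrian knots and
monopoles}, Algebr. Geom. Topol. {\bf 6} (2006).

\bibitem[NW]{NW} K.~Niederkr\"uger and C.~Wendl, {\em Weak symplectic
fillings and holomorphic curves}, Ann. Sci. \'Ec. Norm. Sup\'er.
{\bf 44} (2011).

\bibitem[OSz1]{OSz1} P.~Ozsv\'ath and Z.~Szab\'o, {\em Heegaard Floer
homology and contact structures}, Duke Math. J. {\bf 129} (2005).

\bibitem[OSz2]{OSz2} P.~Ozsv\'ath and Z.~Szab\'o, {\em Holomorphic
disks and genus bounds}, Geom. Topol. {\bf 8} (2004).

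\bibitem[T1]{T1} C.~Taubes, {\em Counting pseudo-holomorphic
submanifolds in dimension $4$}, J. Differential Geom. {\bf 44} (1996).

\bibitem[T2]{T2} C.~Taubes, {\em Seiberg--Witten and Gromov Invariants
for Symplectic $4$-Manifolds}, International Press, 2000.

\bibitem[T3]{T3} C.~Taubes, {\em The structure of pseudo-holomorphic
subvarieties for a degenerate almost complex structure and symplectic
form on $S^1\times B^3$}, Geom. Topol. {\bf 2} (1998).

\bibitem[T4]{T4} C.~Taubes, {\em Embedded contact homology and
Seiberg--Witten Floer cohomology}, Parts I--V, Geom. Topol. {\bf 14}
(2010).

\bibitem[We]{We} C.~Wendl, {\em A hierarchy of local symplectic
filling obstructions for contact $3$-manifolds}, Duke Math. J.
{\bf 162} (2013).

\end{thebibliography}

\end{document}
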